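\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[On non-squeezing and cancellation]{On non-squeezing and cancellation for holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

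\begin{abstract}
We prove a sharp non-squeezing theorem for holomorphic symplectic embeddings with Runge image, in every even dimension. It fails without the Runge condition and, from dimension four on, it fails for volume preserving maps. It therefore follows neither from real symplectic topology nor from function theory alone. The same method shows that Danielewski surfaces, the classical counterexamples to cancellation, satisfy cancellation as holomorphic symplectic manifolds.
\end{abstract}
\maketitle

\section{Introduction}

\begin{definition}
Let $(Y,\Omega_Y)$ and $(X,\Omega_X)$ be Stein manifolds of dimension $2n$ with holomorphic symplectic forms. An injective holomorphic map $\phi:Y\to X$ is a {\em symplectic} embedding if $\phi^*\Omega_X=\Omega_Y$, and a {\em volume preserving} one if $\phi^*\Omega_X^n=\Omega_Y^n$. It is a {\em Runge} embedding if $\phi^*\cO(X)$ is dense in $\cO(Y)$.
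\end{definition}

Runge embeddings are the basic objects in the study of large automorphism groups. Anders\'en and Lempert \cite{AL} showed that a Runge embedding of a star-shaped domain into affine space is a limit of automorphisms. Forstneri\v c \cite{F} proved a symplectic version, and the symplectic theory has since been extended to coadjoint orbits \cite{DW} and to Calogero--Moser spaces \cite{AH}. These are flexibility results, and they run parallel to the volume preserving theory. Some rigidity is inherited from real geometry: a symplectic embedding preserves $\Re\Omega$, and so obeys Gromov's non-squeezing theorem \cite{G}. One may ask whether holomorphic symplectic geometry has any rigidity of its own.

\begin{question}\label{qmain}
Assume that there is a symplectic embedding $Y\to X$ which is homotopic to a volume preserving Runge embedding. Is there a symplectic Runge embedding $Y\to X$?
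\end{question}

The first embedding rules out obstructions coming from periods or from real symplectic topology. The second rules out those coming from function theory or volume. For $n=1$ the answer is trivially yes. We show that it is no for every $n\ge 2$.

Let $p$ be a non-constant monic polynomial with simple roots, and let $Z(p)$ be its set of roots. The associated {\em Danielewski surface} and its symplectic form are
\[
D_p=\{(x,y,z)\in\C^3:xy=p(z)\},\qquad \Omega_p=i\,\frac{dx}{x}\wedge dz .
\]
Throughout, $k\ge 0$ is an integer, and
\[
X_p=D_p\times\C^{2k},\qquad \Omega=\Omega_p+\sum_{j=1}^k d\zeta_{2j-1}\wedge d\zeta_{2j}.
\]
For $R,r>0$ we consider a domain in the affine quadric and a cubic surface, both with the form above:
\[
Q_R=\{xy=z(z-1),\ |\Im z|<R\},\qquad Y_r=\{xy=z(z-1)(z-ir)\}.
\]

\begin{maintheorem}
Let $R,r>0$.
\begin{enumerate}
\item For every $k\ge 0$, a symplectic Runge embedding
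\[
Q_R\times\C^{2k}\longrightarrow Y_r\times\C^{2k}
\]
exists if and only if $R\le r$.
\item For $k\ge 1$ and all $R,r$, there is a symplectic embedding between these manifolds which is homotopic to a volume preserving Runge embedding.
\end{enumerate}
\end{maintheorem}

For $k\ge1$ the variety $X_p$ depends only on the degree of $p$ (\cite{D}, \cite{Fi}). Its symplectic form, on the contrary, determines the roots.

\begin{theorem}\label{tcan}
Let $k\ge0$ and $\deg q\ge 2$.
\begin{enumerate}
\item Every symplectic Runge embedding $X_q\to X_p$ is surjective on $H_2(\,\cdot\,,\Z)$. In particular there is none if $\deg q<\deg p$.
\item There is a symplectic biholomorphism $X_q\to X_p$ if and only if $Z(p)=\pm Z(q)+c$ for some $c\in\C$. In that case $(D_q,\Omega_q)$ and $(D_p,\Omega_p)$ are already isomorphic.
\end{enumerate}
\end{theorem}

The proofs go as follows. Any K\"ahler form on a holomorphic symplectic manifold determines a two-sphere of almost complex structures, whose poles are the given complex structure and its opposite. Positivity forces the curves of a fixed homology class to occur at a single point of this sphere, and a degree argument shows that they do occur. The Runge condition lets us prescribe the K\"ahler form on any compact part of the image of $\phi$, while keeping it standard at infinity. For this reason no growth condition on $\phi$ is needed.

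\begin{remark}\leavevmode
\begin{enumerate}
\item Bounding an embedding by the area of a pseudoholomorphic curve is Gromov's method \cite{G}. Counting curves over the twistor sphere of a hyperk\"ahler metric is due to Kronheimer \cite{K} and Bryan--Leung \cite{BL}; see \cite{LO} for parametrized counts in general and \cite{SV} for a related use of positivity. We apply these ideas to K\"ahler forms which are not Ricci-flat, and which are supplied by holomorphic convexity.
\item The wording of question \ref{qmain} is ours. We know of no earlier obstruction of this kind. The theorem concerns neighbourhoods of a sphere, and has no analogue for balls in these targets (example \ref{exball}).
\end{enumerate}
\end{remark}

\section{Danielewski surfaces}

\subsection{The Gibbons--Hawking metrics}
We write $z=s+it$ and $d^c=i(\bar\partial-\partial)$, and identify $\C$ with the plane $\mu=0$ in the space $\R^3$ with coordinates $(\mu,s,t)$. Fix $\Lambda\ge0$ and put
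\[
\rho_a=\sqrt{\mu^2+|z-a|^2},\qquad V=\Lambda+\sum_{a\in Z(p)}\frac1{2\rho_a}.
\]
The following is classical (\cite{GH}, \cite{Hi}, \cite{L}).

\begin{proposition}\label{pgh}
The equations
\[
|x|^2=e^{2\Lambda\mu}\prod_a(\rho_a+\mu),\qquad |y|^2=e^{-2\Lambda\mu}\prod_a(\rho_a-\mu)
\]
define a smooth function $\mu$ on $D_p$. The map $\pi=(\mu,s,t):D_p\to\R^3$ is the quotient by the circle action $(e^{i\varphi}x,e^{-i\varphi}y,z)$, whose fixed points lie over $Z(p)$. Off these points there is a connection form $\theta$, of period $2\pi$ on the orbits, with $d\theta=*dV$, such that
\[
g_\Lambda=V(d\mu^2+ds^2+dt^2)+V^{-1}\theta^2
\]
extends to a complete hyperk\"ahler metric on $D_p$. It has bounded curvature and positive injectivity radius. Its K\"ahler forms are
\begin{gather*}
\omega_1=d\mu\wedge\theta+V\,ds\wedge dt,\qquad
\omega_2=ds\wedge\theta+V\,dt\wedge d\mu,\\
\omega_3=dt\wedge\theta+V\,d\mu\wedge ds .
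\end{gather*}
The form $\omega_1$ belongs to the given complex structure, for which $Vd\mu+i\theta$ has type $(1,0)$, and $\omega_2+i\omega_3=\Omega_p$.
\end{proposition}

Explicitly, $\theta=d\arg x-\lambda_s\,dt+\lambda_t\,ds$, where $\lambda=\log|x|$ is regarded as a function of $(\mu,s,t)$. We keep the notation $g_\Lambda,\omega_i$ for the product with the flat structure on $\C^{2k}$. For a unit vector $u\in S^2\subset\R^3$, let $J_u$ be the complex structure on $X_p$ with K\"ahler form $\omega_u=\sum u_i\omega_i$.

\begin{lemma}\label{lpot}
On $X_p$ we have $\omega_1=dd^c\Psi_\Lambda$ for the smooth exhaustion
\[
\Psi_\Lambda=\frac12\sum_a\rho_a+\frac\Lambda2\mu^2+\frac\Lambda4|z|^2+\frac14|\zeta|^2 .
\]
\end{lemma}

\begin{proof}
We may take $k=0$. The function $\Psi=\Psi_\Lambda$ satisfies $\Psi_\mu=\mu V$ and $\Delta\Psi=2V$ on $\R^3\setminus Z(p)$. Hence $\Psi_{ss}+\Psi_{tt}=V-\mu V_\mu$. Since $d^c\mu=\theta/V$, we get $d^c\Psi=\mu\theta+\Psi_s\,dt-\Psi_t\,ds$. Using $d\theta=*dV$,
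\[
dd^c\Psi=d\mu\wedge\theta+(\mu V_\mu+\Psi_{ss}+\Psi_{tt})\,ds\wedge dt=\omega_1 .
\]
Near a fixed point, $\Psi$ differs from a smooth potential by a continuous function which is pluriharmonic off that point. So $\Psi$ is smooth.
\end{proof}

\subsection{Spheres and their periods}
An arc in $\R^3$ which joins a root $a$ to a root $b$ and avoids the other roots has a two-sphere as its preimage in $D_p$. Denote its class by $e_b-e_a$. The surface $D_p$ retracts onto a chain of such spheres, and
\[
H_2(X_p,\Z)=H_2(D_p,\Z)=\Big\{\sum_a n_ae_a:\ \sum_a n_a=0\Big\}.
\]
We give this group the intersection form of the {\em surface} $D_p$, which is $-\sum n_an'_a$. The periods are
\begin{equation}\label{eper}
\int_{e_b-e_a}\Omega=2\pi(b-a).
\end{equation}

Call the class $e_b-e_a$ {\em straight} if $a\neq b$ and the segment $[a,b]$ contains no other root. Its {\em direction} is $(b-a)/|b-a|\in S^2$. We write $\Sigma_{ab}=\pi^{-1}[a,b]$. Straight classes are primitive. Those of a given direction are linearly independent, because the corresponding segments form no cycle.

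\begin{lemma}\label{lsph}
The images of the non-constant $J_u$-holomorphic maps $S^2\to X_p$ are the spheres $\Sigma_{ab}\times\{\zeta\}$, where $e_b-e_a$ is straight of direction $u$.
\end{lemma}

\begin{proof}
By the formulae for the $\omega_i$, the composition of $\pi$ with the orthogonal projection to $u^\perp\simeq\C$ is $J_u$-holomorphic. It is therefore constant on a holomorphic sphere, and so is $\zeta$. The preimage in $D_p$ of a line parallel to $u$ is a $J_u$-analytic curve. Its irreducible components lie over the intervals into which the roots cut the line, and the compact ones are the $\Sigma_{ab}$.
\end{proof}

Given a family $(J_u)_{u\in S^2}$ of almost complex structures, we call a $J_u$-holomorphic sphere $f$ {\em regular} if the linearization of $(u,f)\mapsto\bar\partial_{J_u}f$, with respect to both variables, is surjective.

\begin{lemma}\label{lreg}
The embedded spheres $\Sigma_{ab}\times\{\zeta\}$ are regular.
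\end{lemma}

\begin{proof}
The derivative in $f$ is the Dolbeault operator of $f^*TX_p$. The normal bundle is $\cO(-2)\oplus\cO^{2k}$, so the cokernel has real dimension two. It suffices to show that $T_uS^2$ injects into it.

Let $\dot u$ map to zero. Then there is a path $(u_\epsilon,f_\epsilon)$ through $(u,f)$, with $u_\epsilon=u+\epsilon\dot u+O(\epsilon^2)$, such that $\bar\partial_{J_{u_\epsilon}}f_\epsilon=O(\epsilon^2)$. Let $v$ be a unit vector orthogonal to $u$. Since $\omega_v(\xi,J_{u_\epsilon}\xi)=(v\cdot u_\epsilon)|\xi|^2$,
\[
\int f_\epsilon^*\omega_v=\epsilon\,(v\cdot\dot u)\operatorname{Area}(f)+O(\epsilon^2).
\]
The left side is constant because $\omega_v$ is closed. Hence $\dot u=0$.
\end{proof}

\section{The twistor sphere of a K\"ahler form}

\subsection{From a complex structure to its opposite}
Let $(X,I)$ be a complex manifold with a holomorphic symplectic form $\Omega=\omega_2+i\omega_3$. Let $\omega$ be any K\"ahler form on $X$, and let $h=\omega(\cdot,I\cdot)$ be its metric.

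\begin{lemma}\label{ltw}
These data determine, pointwise and smoothly, a Riemannian metric $g$ and $g$-orthogonal almost complex structures $J_u$, $u\in S^2$, with $J_{(\pm1,0,0)}=\pm I$ and
\begin{equation}\label{epos}
\omega(\xi,J_u\xi)=u_1|\xi|_h^2,\qquad
\Omega(\xi,J_u\xi)=(u_2+iu_3)|\xi|_g^2 .
\end{equation}
They do not change when $\omega$ is multiplied by a positive constant. If $(\omega,\omega_2,\omega_3)$ is a hyperk\"ahler triple, they are its metric and its complex structures.
\end{lemma}

\begin{proof}
Define $A$ by $\omega_2=h(A\cdot,\cdot)$. It is invertible and $h$-skew. It anticommutes with $I$, because $\Omega$ has type $(2,0)$. The positive operator $P=(-A^2)^{1/2}$ commutes with $A$ and $I$. Put
\[
J=AP^{-1},\qquad K=IJ,\qquad g=h(P\cdot,\cdot).
\]
Then $I,J,K$ satisfy the quaternion relations and are orthogonal for both $g$ and $h$. Moreover
\[
\omega=h(I\cdot,\cdot),\qquad \omega_2=g(J\cdot,\cdot),\qquad
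\omega_3=-\omega_2(I\cdot,\cdot)=g(K\cdot,\cdot).
\]
So $J_u=u_1I+u_2J+u_3K$ satisfies \eqref{epos}. Multiplying $\omega$ by $c$ divides $A$ and $P$ by $c$. In the hyperk\"ahler case $P$ is the identity.
\end{proof}

We call $(J_u)$ the {\em twistor family} of $\omega$. By \eqref{epos}, the closed form $u_1\omega+u_2\omega_2+u_3\omega_3$ tames $J_u$.

\subsection{Extending K\"ahler forms from Runge domains}
Call a K\"ahler form on $X_p$ {\em admissible} if it is exact and equals a constant multiple of $dd^c\Psi_0$ outside a compact set. Outside that set its twistor family is the one of $g_0$.

\begin{lemma}\label{lext}
Let $\phi:Y\to X_p$ be a Runge embedding, $\Psi$ a smooth strictly plurisubharmonic function on $Y$, and $E\subset Y$ a compact set. Then there is an admissible form $\omega$ with $\phi^*\omega=dd^c\Psi$ near $E$.
\end{lemma}

\begin{proof}
Identify $Y$ with its image, and let $\hat E$ be the holomorphic hull of $E$ in $X_p$. By the Runge property, $\hat E\cap Y$ is the hull of $E$ in $Y$, which is compact. It is thus open and closed in $\hat E$, and the Oka--Weil theorem gives $\hat E\subset Y$. By \cite[Theorem 5.1.6]{Ho}, there is a smooth strictly plurisubharmonic exhaustion $\psi$ of $X_p$ which is negative on $E$ and positive off $Y$. After scaling, $\psi<-2$ on $E$.

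For large $M$, the function $M(\psi+1)$ is less than $\Psi-1$ near $E$, and greater than $\Psi+1$ near $\{\psi=0\}$. Take the regularized maximum \cite[I.5.18]{De} of $\Psi$ and $M(\psi+1)$ on $\{\psi\le0\}$, and extend it by $M(\psi+1)$. This is a strictly plurisubharmonic function $\Psi'$ on $X_p$ which equals $\Psi$ near $E$.

Now choose $c$ with $\Psi_0-c<-2$ on $E$, and repeat the construction with $\Psi'$ and $\Psi_0-c$ in place of $\Psi$ and $\psi$. The resulting function is a potential for the required form.
\end{proof}

\subsection{Monotonicity}
We use the following standard estimate \cite[\S4]{S}.

\begin{lemma}\label{lmon}
Let $g$ be a complete metric of bounded curvature and positive injectivity radius, and let $c>0$. There are $\delta_0,\kappa>0$ with the following property. Let $J$ be an almost complex structure and $\eta$ a closed two-form, with $|J|,|\eta|\le c^{-1}$ and $\eta(\xi,J\xi)\ge c|\xi|^2$. Consider a compact connected non-constant $J$-curve through the centre of a ball of radius $\delta\le\delta_0$, with no boundary in that ball. Then its area in the ball is at least $\kappa\delta^2$.
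\end{lemma}

Placing disjoint balls along a connected curve, we obtain a bound for its diameter in terms of its area.

\section{Existence of spheres for admissible forms}\label{scount}

Fix a straight class $C=e_b-e_a$ of $X_p$, and a smooth map $\sigma:S\to X_p$ from a closed oriented surface.

A {\em $C$-curve} of a family $(J_u)$ is a stable map of genus zero and class $C$ which is $J_u$-holomorphic for some $u$. For our families $c_1=0$. The regular simple $C$-spheres with one marked point therefore form a naturally oriented manifold of real dimension $4k+2$, with an evaluation map to $X_p$.

We call the family {\em clean} if every $C$-curve meeting $\sigma(S)$ is a regular simple sphere, and the evaluation map is transverse to $\sigma$. The intersections can then be counted with signs.

\begin{proposition}\label{pcount}
Consider the twistor family and the metric $g$ of an admissible form $\omega$.
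\begin{enumerate}
\item Every $C$-curve has $g$-area $2\pi|b-a|$, and its parameter $u$ is the direction of $C$.
\item If the family is clean, the signed count is $\pm\,C\cdot\sigma_*[S]$.
\item If $C\cdot\sigma_*[S]\ne0$, some $C$-curve meets $\sigma(S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Integrate \eqref{epos} over the curve. Since $\omega$ is exact, $u_1=0$. By \eqref{eper}, the area times $u_2+iu_3$ equals $2\pi(b-a)$. This proves (1).

If no $C$-curve meets $\sigma(S)$, the family is clean with count zero. So (3) follows from (2), which we now prove.

The forms $\omega^\tau=(1-\tau)dd^c\Psi_0+\tau\omega$, for $0\le\tau\le1$, are admissible. Their twistor families $J_{u,\tau}$ are independent of $\tau$ outside a compact set. They are tamed by the closed forms $u_1\omega^\tau+u_2\omega_2+u_3\omega_3$, with uniform constants relative to $g_0$, and these forms have integral at most $2\pi|b-a|$ on $C$. All this persists under uniformly small perturbations of the $J_{u,\tau}$.

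By lemma \ref{lmon}, the $C$-curves meeting a bounded neighbourhood of $\sigma(S)$ stay in one compact set, for all such perturbations. Gromov compactness thus applies to them. Together with the implicit function theorem, it shows that a clean family has a finite count, and remains clean with the same count under $C^\infty$-small changes of the family and of $\sigma$.

We may therefore assume $\sigma$ transverse to $\Sigma_{ab}\times\C^{2k}$. For $\tau=0$, lemma \ref{lsph} and the linear independence of the straight classes of one direction show that the $C$-curves are exactly the spheres $\Sigma_{ab}\times\{\zeta\}$. By lemma \ref{lreg} this family is clean. Its evaluation map is the inclusion of the connected submanifold $\Sigma_{ab}\times\C^{2k}$, so its count is $\pm\,C\cdot\sigma_*[S]$.

Make a small generic perturbation of the three-parameter family $J_{u,\tau}$, supported in a large compact set. Consider the simple stable maps modelled on a tree with $e$ edges, with one marked point constrained by $\sigma$. By the transversality theorem \cite[\S6.2]{MS}, those lying in the region of perturbation form a manifold of dimension
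\[
(4k+4)-6+2-2e+3-(4k+2)=1-2e,
\]
in every homology class. (The parameters cause no difficulty: one makes the map from $S^2\times[0,1]$ to the space of almost complex structures transverse to the Fredholm projections from the universal moduli spaces.) So there are none with $e\ge1$.

Each stable map has an underlying simple stable map with the same image and the same value at the marked point \cite[\S6.1]{MS}. Hence a $C$-curve meeting $\sigma(S)$ has the image of a single simple sphere. As $C$ is primitive, it is that sphere.

The moduli space with $e=0$ and class $C$ is consequently compact. It is an oriented one-dimensional cobordism between the intersections for $\tau=0$ and those for $\tau=1$, so the two counts agree.
\end{proof}

\section{The Runge condition implies non-squeezing}

\subsection{An area estimate}
In this section $q=z(z-1)$. We give $X_q$ the metric $g_\Lambda$ and the complex structure $K=J_{(0,0,1)}$. For this structure $w=\mu+is$ is holomorphic, and $Vdt+i\theta$ has type $(1,0)$.

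\begin{lemma}\label{larea}
Let $0<\epsilon<R'$ and $\Lambda^2\epsilon^2\ge2\pi$. Let $\mathcal I$ be one of the intervals $(\epsilon,R')$ and $(-R',-\epsilon)$. Let $f:T\to X_q$ be a $K$-holomorphic map from a Riemann surface, possibly nodal, such that $\{t\circ f=c\}$ is compact and non-empty for all $c\in\mathcal I$. Then
\[
\operatorname{Area}(f)\ge2\pi(R'-\epsilon).
\]
\end{lemma}

\begin{proof}
Projection to $D_q$ does not increase area, so we may take $k=0$. Fix a conformal metric on $T$, and let $|w'|$ be the factor by which $w\circ f$ stretches lengths. The formula for $\omega_3$ gives the area density $V(|\nabla t|^2+|w'|^2)$.

For almost every $c\in\mathcal I$, the level set is a non-empty union of circles on which $\nabla t\neq0$. By the coarea formula it suffices to prove, for each such circle $\gamma$, that
\[
F:=\oint_\gamma\Big(V|\nabla t|+\frac{V|w'|^2}{|\nabla t|}\Big)\ \ge\ 2\pi .
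\]
Orient $\gamma$ so that $\theta$ takes the value $V|\nabla t|$ on its unit tangent. Put $H=\oint_\gamma\theta>0$, and let $\ell$ be the Euclidean length of the loop $w(\gamma)$. Since $V\ge\Lambda$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{ecs}
F\ge H+\Lambda^2\ell^2/H .
\end{equation}

The plane $\{t=c\}\subset\R^3$ is at distance at least $\epsilon$ from both roots. On it $d\theta=V_t\,d\mu\wedge ds$, with $|V_t|\le\epsilon^{-2}$. The cone over the loop $\pi(\gamma)$ from one of its points has area at most $\ell^2$. By Stokes' theorem there is an integer $m$ with
\[
|H-2\pi m|\le\epsilon^{-2}\ell^2 .
\]
Hence \eqref{ecs} yields $F\ge H+2\pi|H-2\pi m|/H$.

If $H\ge2\pi$, the first term suffices. If $m\le0$, the second term is at least $2\pi$. In the remaining case the second term is at least $2\pi-H$.
\end{proof}

\subsection{Proof of the Main Theorem, part (1)}
For all $R$ and $r$, the map
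\begin{equation}\label{eiota}
\iota:Q_R\to Y_r,\qquad \iota(x,y,z)=(x,(z-ir)y,z),
\end{equation}
preserves $dx\wedge dz/x$. It is injective, because $x\neq0$ and $y=q(ir)/x$ wherever $z=ir$. If $R\le r$, its image is $\{|\Im z|<R\}\subset Y_r$. This is a sublevel set of a continuous plurisubharmonic function, hence Runge. So $\iota\times\mathrm{id}$ is a symplectic Runge embedding.

Conversely, let $\phi$ be a symplectic Runge embedding, and suppose $R>r$. Choose $\epsilon>0$ and $r+\epsilon<R'<R''<R$. Then choose $\Lambda\ge1$ with $\Lambda^2\epsilon^2\ge2\pi$, and give $X_q$ the metric $g_\Lambda$. Let $S=\Sigma_{01}\times\{0\}$. For a large number $N$, put
\begin{align*}
W&=\{|t|<R',\ \dist(\cdot,S)<N\},\\
E&=\{|t|\le R'',\ \dist(\cdot,S)\le N+1\}.
\end{align*}
The set $E$ is compact in $Q_R\times\C^{2k}$. Let $\delta=\min(1,R''-R',\delta_0)$, with $\delta_0$ given by lemma \ref{lmon} for $g_\Lambda$. Since $|dt|\le\Lambda^{-1/2}\le1$, the $\delta$-balls centred in $W$ lie in $E$. We fix $N$ so large that
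\[
\Big\lfloor\frac{N-1}{2\delta}\Big\rfloor\kappa\delta^2>2\pi r .
\]

By lemmas \ref{lpot} and \ref{lext}, there is an admissible form $\omega$ on $Y_r\times\C^{2k}$ with $\phi^*\omega=dd^c\Psi_\Lambda$ near $E$. As $\phi$ is symplectic, the metric and twistor family of $\omega$ pull back near $E$ to those of $g_\Lambda$. We identify $E$ with $\phi(E)$.

The periods $2\pi$ and $2\pi ir$ of $Y_r$ are independent over $\Z$, and $S$ has period $2\pi$. Hence $\phi_*[S]=e_1-e_0$. The straight class $C=e_{ir}-e_0$ has direction $(0,0,1)$, and $C\cdot\phi_*[S]=-1$. Proposition \ref{pcount} provides a $K$-holomorphic stable map $f$ of area $2\pi r$ which meets $S$.

Let $T$ be a connected component of $f^{-1}(W)$ whose image meets $S$. By lemma \ref{lmon} and the choice of $N$, the set $f(T)$ stays within distance $N-1$ of $S$. Thus $|t\circ f|=R'$ on the boundary of $T$.

This boundary is not empty. Otherwise $f$ would be a compact $K$-curve in $X_q$, which lemma \ref{lsph} excludes because the roots of $q$ are real. Since $t=0$ on $S$, the map $f|_T$ satisfies the hypothesis of lemma \ref{larea}. Therefore
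\[
2\pi r\ge\operatorname{Area}(f|_T)\ge2\pi(R'-\epsilon)>2\pi r,
\]
a contradiction. \qed

\section{Symplectic cancellation}

\begin{lemma}\label{lcan}
Let $\phi:X_q\to X_p$ be a symplectic Runge embedding, let $C$ be a straight class of $X_p$, and let $\alpha\in H_2(X_q,\Z)$.
\begin{enumerate}
\item If $C\cdot\phi_*\alpha\ne0$, then $C$ is the image of a sum of straight classes of $X_q$, all having the direction of $C$.
\item If $\phi_*$ is injective and $C=\phi_*\beta$ with $\beta$ straight, then
\[
|C\cdot\phi_*\alpha|=|\beta\cdot\alpha| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $\alpha$ by $\sigma:S\to X_q$. Let $E$ be the closed $N$-neighbourhood of $\sigma(S)$ for the metric $g_0$ of $X_q$. Apply lemma \ref{lext} to $E$ and to the potential $\Psi_0$ of $X_q$. By proposition \ref{pcount}(1), the area of the $C$-curves of the resulting twistor family is independent of $N$. For large $N$, lemma \ref{lmon} therefore shows that those meeting $\phi(\sigma(S))$ lie in the interior of $\phi(E)$. Their components are then described by lemma \ref{lsph}, and (1) follows from proposition \ref{pcount}(3).

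For (2), write $\beta=e_b-e_a$ and take $\sigma$ transverse to $\Sigma_{ab}\times\C^{2k}$. The curves just considered have class $\beta$ in $X_q$. So they are exactly the spheres $\Sigma_{ab}\times\{\zeta\}$ which meet $\sigma(S)$. By lemma \ref{lreg} the family is clean, with count $\pm\,\beta\cdot\alpha$. Now apply proposition \ref{pcount}(2).
\end{proof}

\begin{proof}[Proof of theorem \ref{tcan}]
(1) The image $G$ of $\phi_*$ is non-zero, because $\Omega$ has a non-zero period on $X_q$. Order the roots $a_1,\dots,a_d$ of $p$ by a real linear function which separates them. The classes $C_j=e_{a_{j+1}}-e_{a_j}$ are straight, form a basis, and satisfy $C_j\cdot C_{j+1}=1$.

The intersection form is non-degenerate, so some $C_j$ is not orthogonal to $G$. By lemma \ref{lcan}(1), this $C_j$ lies in $G$. Its neighbours are then not orthogonal to $G$ either. By induction $G$ contains the whole basis.

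(2) Let $\phi$ be a symplectic biholomorphism. For a direction $u$, let $M_p(u)$ be the free commutative monoid generated by the straight classes of $X_p$ of direction $u$. Applying lemma \ref{lcan}(1) to $\phi$ and to $\phi^{-1}$ gives $\phi_*M_q(u)=M_p(u)$. An isomorphism of free commutative monoids matches their generators. Hence $\phi_*$ sends straight classes to straight classes.

Let $\beta$ be straight. By lemma \ref{lcan}(2), the linear forms $\alpha\mapsto\phi_*\beta\cdot\phi_*\alpha$ and $\alpha\mapsto\beta\cdot\alpha$ agree up to a sign. Both equal $-2$ at $\alpha=\beta$, so they agree. Straight classes generate $H_2$, and thus $\phi_*$ is an isometry.

Up to sign, every isometry of the root lattice $A_{d-1}$ is a permutation of the coordinates. So there are a bijection $\nu:Z(q)\to Z(p)$ and a fixed sign with $\phi_*(e_b-e_a)=\pm(e_{\nu(b)}-e_{\nu(a)})$. By \eqref{eper}, $\nu(a)=\pm a+c$.

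Conversely, translations in $z$ and the map $(x,y,z)\mapsto(y,(-1)^dx,-z)$ are symplectic isomorphisms between the corresponding surfaces.
\end{proof}

\section{Examples}

We now check that the results fail when ``symplectic'' is weakened to ``volume preserving''. The tool is Danielewski's fibre product trick (\cite{D}, \cite{Fi}).

\begin{proposition}\label{pdan}
Let $k\ge1$, and let $\nu:Z(q)\to Z(p)$ be a bijection. There is a volume preserving algebraic isomorphism $X_q\to X_p$ which sends each class $e_b-e_a$ to $e_{\nu(b)}-e_{\nu(a)}$.
\end{proposition}

\begin{proof}
Let $L_a\subset D_q$ be the line $\{x=0,\ z=a\}$. The open set $\{x\ne0\}\cup L_a$ is isomorphic to $\C^2$, with coordinates $x$ and $v_a=(z-a)/x$. On overlaps, $v_b=v_a+(a-b)/x$. Thus $x$ makes $D_q$ a principal $(\C,+)$-bundle over the affine line with one origin for each root.

Use $\nu$ to identify this base with that of $D_p$. The fibre product is a principal $(\C,+)$-bundle over each of the two affine surfaces, and is therefore trivial over each. This gives $D_q\times\C\simeq D_p\times\C$, with $L_a\times\C$ corresponding to $L_{\nu(a)}\times\C$.

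The intersection number of $\sum n_ae_a$ with $L_a$ is $n_a$, up to a universal sign. This determines the action on $H_2$. The Jacobian of the isomorphism is a regular function without zeros. It is constant, since $X_q$ contains a dense affine space. Rescaling one coordinate $\zeta_j$ makes it equal to $1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (2)]
The map $\iota\times\mathrm{id}$ given by \eqref{eiota} is a symplectic embedding for all $R$ and $r$. By part (1) and proposition \ref{pdan}, there is also a volume preserving Runge embedding
\[
Q_R\times\C^{2k}\longrightarrow Y_R\times\C^{2k}\simeq Y_r\times\C^{2k},
\]
where we take $\nu$ fixing $0$ and $1$. Both maps send the class of $\Sigma_{01}$ to $e_1-e_0$. The source retracts onto this sphere and the target is simply connected, so the maps are homotopic.
\end{proof}

\begin{corollary}
In each even dimension $2n\ge4$ there is a smooth affine variety carrying infinitely many algebraic symplectic forms, all with the same volume form and the same group of periods, no two of which are related by a holomorphic automorphism.
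\end{corollary}

\begin{proof}
Take $p_m=z(z-1)(z-i-m)$ for $m\in\Z$, and $k=n-1$. The group of periods is always $2\pi\Z[i]$. Proposition \ref{pdan} identifies the varieties $X_{p_m}$ together with their volume forms. The differences of the roots of $p_m$ are $\pm1$, $\pm(i+m)$ and $\pm(i+m-1)$, and this set determines $m$. Now apply theorem \ref{tcan}(2).
\end{proof}

\begin{example}\label{exball}
Balls of every radius in $\C^{2k+2}$ have symplectic Runge embeddings into every $X_p$.

Indeed, let $\Delta$ be a disc containing no root. Then $\{z\in\Delta\}\simeq\C^*\times\Delta$ is Runge in $D_p$, and so is its subdomain $\{|\log x|<1\}\times\Delta$. In the coordinates $(i\log x,z)$ this is a bidisc with the standard form. The disc $\Delta$ can be arbitrarily large, and a linear symplectic map makes the two radii equal.
\end{example}

\section{Rigidity without periods?}

The argument of \S\ref{scount} uses a hyperk\"ahler metric of bounded geometry with an exhausting potential, and a primitive class whose spheres can be listed. One may expect it to apply to other affine symplectic varieties.

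\begin{question}
Do Calogero--Moser spaces, semisimple coadjoint orbits and smooth affine quiver varieties satisfy holomorphic symplectic cancellation?
\end{question}

The constant in the Main Theorem is a period of $\Omega$. If $\Omega$ and $\omega$ are both exact, then \eqref{epos} shows that the twistor family has no compact curves at all, and our method gives nothing.

\begin{question}
Does question \ref{qmain} have a positive answer when $\Omega_X$ is exact, for instance when $X=\C^{2n}$?
\end{question}

\end{document}
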